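\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Coef}{\operatorname{Coef}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Pseudo-effective thresholds on leaves and the global ACC for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
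We give a short proof of the global ACC for foliated threefolds with real DCC coefficients, a theorem of Liu, Meng, and Xie. We show that each coefficient of the boundary is a pseudo-effective threshold of a usual log smooth pair. The proof uses neither uniform rational polytopes nor the minimal model program for foliations, and it yields the global ACC for all foliations of bounded rank in every dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec: introduction}

All varieties in this paper are defined over $\Cc$.

The global ACC of Hacon, M\textsuperscript{c}Kernan, and Xu \cite[Theorem 1.5]{HMX14} says that only finitely many elements of a DCC set occur as coefficients of lc log Calabi-Yau pairs of a given dimension. With the development of the minimal model program (MMP) for foliations (cf. \cite{CS20,CS21}), it became natural to ask whether this remains true when $K_X$ is replaced by the canonical divisor of a foliation.

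Y.-A. Chen answered the question for surfaces \cite[Theorem 2.5]{Che22}. For threefolds, Liu, Luo, and Meng treated rational coefficients \cite[Theorem 1.1]{LLM23}, and Liu, Meng, and Xie treated real coefficients \cite[Theorem 1.1]{LMX24}. In higher dimensions, Das, Liu, and Mascharak settled the cases of algebraically integrable foliations and of foliations of rank one \cite[Theorem 1.2, Corollary 1.3]{DLM23}; see \cite{CHLX23} for algebraically integrable generalized foliated quadruples. Our purpose is to give a short proof of the following statement.

\begin{thm}\label{thm: global acc}
For every positive integer $r$ and every DCC set $\Gamma\subset[0,1]$, there is a finite subset $\Gamma_0\subset\Gamma$ with the following property. If $(X,\Ff,B)$ is a projective lc foliated triple with $\rk\Ff\leq r$ and $K_{\Ff}+B\equiv 0$, and the coefficients of $B$ lie in $\Gamma$, then they lie in $\Gamma_0$.
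\end{thm}

The case $r=3$ contains \cite[Theorem 1.1]{LMX24}. Theorem \ref{thm: global acc} does not restrict $\dim X$ and does not assume that $\Ff$ is algebraically integrable. We are not aware of an earlier proof in this generality.

\begin{rem}[Comparison with earlier proofs]
The proof in \cite{LMX24} reduces real coefficients to rational ones by constructing uniform rational lc polytopes. It relies on reduction of singularities and the MMP for foliated threefolds, adjunction to invariant lc centers, the ACC for foliated lc thresholds, a canonical bundle formula, and index theorems, with separate arguments for each rank. The results of \cite{DLM23,CHLX23} rely on adjunction and on special birational models of algebraically integrable foliations, and they do not cover foliations of rank two on threefolds whose general leaf is not algebraic.

We use none of these tools. We quote the existence of Mori fiber spaces and the ACC theorems for usual pairs, the algebraicity criterion of Campana and P\u{a}un, and weak positivity for fibrations. They are stated in Section \ref{sec: preliminaries}, and none of them involves the singularities of a foliation. Real coefficients cost only the perturbation in Lemma \ref{lem: non pseff}. We bypass, and do not reprove, the existence of uniform rational lc polytopes \cite[Theorem 1.3]{LMX24}.
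\end{rem}

Theorem \ref{thm: global acc} follows from a statement about a single triple, in which no DCC set appears. We write $\Coef(D)$ for the set of non-zero coefficients of an $\Rr$-divisor $D$.

\begin{thm}\label{thm: reduction}
Let $(X,\Ff,B)$ be a projective lc foliated triple with $K_{\Ff}+B\equiv 0$, and let $b\in\Coef(B)$. Then there is a projective lc pair $(W,B_W)$ such that $1\leq\dim W\leq\rk\Ff$, $K_W+B_W\equiv 0$, and
$$b\in\Coef(B_W)\subset\Coef(B)\cup\{1\}.$$
\end{thm}

This also identifies the optimal set $\Gamma_0$ when $1\in\Gamma$.

\begin{cor}\label{cor: same sets}
Let $r$ be a positive integer and $1\in\Gamma\subset[0,1]$. A number occurs as a coefficient of a projective lc foliated triple $(X,\Ff,B)$ with $\rk\Ff\leq r$, $K_{\Ff}+B\equiv 0$, and $\Coef(B)\subset\Gamma$ if and only if it occurs as a coefficient of such a triple with $\Ff=T_X$.
\end{cor}

\noindent\textit{Idea and sketch of the proof}. Let $S$ be a component of $B$ with coefficient $b$. Since $B\neq 0$, the divisor $K_{\Ff}$ has negative degree with respect to a polarization of $X$. The positive part $\Hh$ of the Harder-Narasimhan filtration of $\Ff$ is then a non-zero algebraically integrable foliation. We pass to a log resolution on which $\Hh$ is induced by a morphism, give every exceptional divisor the coefficient $1$, and restrict to a very general fiber $V$. This gives a log smooth pair $(V,C_V+bS_V)$ with two properties.
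\begin{enumerate}
\item $K_V+C_V+bS_V$ is pseudo-effective. This is because the canonical divisor of $\Ff$ restricts to $K_V$, and $(X,\Ff,B)$ is lc.
\item $K_V+C_V+tS_V$ is not pseudo-effective for $0\leq t<b$. This is because $\deg K_{\Hh}\leq\deg K_{\Ff}$, so $K_{\Hh}+B-(b-t)S$ has negative degree, and weak positivity transfers this negativity to $V$.
\end{enumerate}
Thus $b$ is a pseudo-effective threshold on $V$, and the foliation plays no further role. A known argument then finds $W$ as a fiber of a Mori fiber space birational to $V$.

The individual steps come from earlier work. Producing foliations from Harder-Narasimhan filtrations goes back to Miyaoka \cite{Miy87} and to Shepherd-Barron's account in \cite[Chapter 9]{Kol+92}. Algebraically integrable subfoliations were already applied to the global ACC in \cite{LLM23,LMX24}. Combining such subfoliations with weak positivity is a method of Campana and P\u{a}un \cite{CP15,CP19} and of Druel \cite{Dru17}. The passage from a threshold to a Mori fiber space is due to Demailly, Hacon, and P\u{a}un \cite[Proposition 8.7]{DHP13} and to Gongyo \cite[Lemma 3.1]{Gon15}. What we add is the observation that (1) and (2) hold on the same fiber, for every component of $B$. In particular, every component of $B$ is horizontal over the space of leaves of $\Hh$. Vertical components, which are the main difficulty for the fibrations used in \cite{LMX24}, therefore never arise.

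\medskip

\noindent\textit{Structure of this paper}. Section \ref{sec: preliminaries} fixes notation and states the results that we quote. Section \ref{sec: subfoliations} constructs $\Hh$ and proves the lemmas behind (1) and (2). Section \ref{sec: thresholds} deals with pseudo-effective thresholds of usual pairs. Section \ref{sec: proofs} proves the statements of this introduction.

\section{Preliminaries}\label{sec: preliminaries}

Our terminology for usual pairs is that of \cite{KM98,BCHM10}.

\subsection{Sets and divisors}

\begin{defn}
A subset of $\Rr$ is a \emph{DCC set} (resp. an \emph{ACC set}) if it contains no infinite strictly decreasing (resp. strictly increasing) sequence. A \emph{log smooth pair} $(Y,\Delta)$ consists of a smooth variety $Y$ and an $\Rr$-divisor $\Delta$ with simple normal crossing support and coefficients in $[0,1]$. A \emph{contraction} is a projective morphism $f\colon Y\to Z$ with $f_*\Oo_Y=\Oo_Z$; we allow $Z$ to be a point. A \emph{very general} fiber is a fiber over a point outside a countable union of proper closed subsets of $Z$.
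\end{defn}

Let $X$ be a normal projective variety of dimension $n$ with a fixed ample Cartier divisor $A$. For an $\Rr$-divisor $D$ on $X$, not necessarily $\Rr$-Cartier, we put $\deg D:=D\cdot A^{n-1}$. All resolutions are taken to be projective. If $h\colon Y\to X$ is a resolution and $D$ is an $\Rr$-divisor on $Y$, the projection formula gives
\begin{equation}\label{eq: degree}
D\cdot(h^*A)^{n-1}=\deg h_*D.
\end{equation}
Since $h^*A$ is nef, this number is non-negative whenever $D$ is pseudo-effective.

\subsection{Foliations}

\begin{defn}
A \emph{foliation} on a normal variety $X$ is a saturated subsheaf $\Ff\subset T_X$ that is closed under the Lie bracket. Its \emph{canonical divisor} is given by $\Oo_X(-K_{\Ff})\cong\det\Ff$. A foliation is determined by its restriction to any dense open set. Hence a projective birational morphism $h\colon Y\to X$ of normal varieties gives an inclusion-preserving bijection $\Ff\mapsto\Ff_Y$ between foliations on $X$ and on $Y$. We choose canonical divisors so that $h_*K_{\Ff_Y}=K_{\Ff}$.

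A foliation is \emph{induced} by a dominant rational map $f$ if it equals $\ker df$ on a dense open set. In this case it is called \emph{algebraically integrable}. This is equivalent to the algebraicity of its general leaves (cf. \cite[Lemma 3.2]{AD13}).
\end{defn}

\begin{defn}
A \emph{foliated triple} $(X,\Ff,B)$ consists of a foliation $\Ff$ on a normal variety $X$ and an $\Rr$-divisor $B\geq 0$ such that $K_{\Ff}+B$ is $\Rr$-Cartier. For $h\colon Y\to X$ as above, write $K_{\Ff_Y}+B_Y=h^*(K_{\Ff}+B)$. The triple is \emph{lc} if, for every such $h$ and every prime divisor $E$ on $Y$, we have $\mult_EB_Y\leq 0$ when $E$ is $\Ff_Y$-invariant and $\mult_EB_Y\leq 1$ otherwise.
\end{defn}

We will only use that the coefficients of $B_Y$ are at most $1$.

\subsection{Slopes and positivity}\label{subsec: slopes}

Let $Y$ be a smooth projective variety and $\alpha$ a \emph{movable class}, that is, a curve class which is non-negative on all effective divisors. The slope of a non-zero torsion-free sheaf $\Ee$ is $c_1(\Ee)\cdot\alpha/\rk\Ee$. We recall the following facts from \cite{GKP16} and \cite[Section 2]{CP19}. The sheaf $\Ee$ has a Harder-Narasimhan filtration, whose graded pieces are torsion-free and semistable with strictly decreasing slopes. The first and last of these slopes are denoted by $\mu_{\max}(\Ee)$ and $\mu_{\min}(\Ee)$. They do not change when $\Ee$ is replaced by $\Ee^{\vee\vee}$. We have
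$$\mu_{\min}\big((\Ee\otimes\Ee)^{\vee\vee}\big)=2\mu_{\min}(\Ee),$$
and $\operatorname{Hom}(\Ee,\Ee')=0$ whenever $\mu_{\min}(\Ee)>\mu_{\max}(\Ee')$.

The next theorem extends a criterion of Bogomolov and McQuillan \cite{BM16}.

\begin{thm}[{\cite[Theorem 1.1]{CP19}}]\label{thm: algebraicity}
Let $\Hh\neq 0$ be a foliation on a smooth projective variety. If $\mu_{\min}(\Hh)>0$ with respect to some movable class, then $\Hh$ is algebraically integrable.
\end{thm}

We use weak positivity in the following form.

\begin{thm}[{\cite[Proposition 4.1]{Dru17}; cf. \cite[Theorem 2.11]{CP15}}]\label{thm: weak positivity}
Let $f\colon Y\to Z$ be a contraction between smooth projective varieties with $\dim Y>\dim Z$, and let $\Hh$ be the foliation induced by $f$. Let $(Y,\Theta)$ be a log smooth pair and $m$ a positive integer such that $m\Theta$ is integral. If $H^0(V,m(K_V+\Theta|_V))\neq 0$ for a general fiber $V$ of $f$, then $K_{\Hh}+\Theta$ is pseudo-effective.
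\end{thm}

\subsection{Usual pairs}

\begin{thm}[{\cite[Corollary 1.3.3]{BCHM10}}]\label{thm: mfs}
Let $(V,\Delta)$ be a projective log smooth pair such that $K_V+\Delta$ is not pseudo-effective. Then some $(K_V+\Delta)$-MMP ends with a Mori fiber space. In particular, there are a birational map $\phi\colon V\dashrightarrow V'$ which extracts no divisor and a contraction $V'\to T$ with $\dim T<\dim V'$, such that $V'$ is projective and $\Qq$-factorial, $(V',\phi_*\Delta)$ is lc, $\rho(V'/T)=1$, and $-(K_{V'}+\phi_*\Delta)$ is ample over $T$.
\end{thm}

The reference is stated for klt pairs, and the usual perturbation allows the coefficient $1$. Namely, for $H$ ample and $0<\epsilon\ll 1$, the divisor $K_V+\Delta+\epsilon H$ is not pseudo-effective, $\Delta+\epsilon H$ is $\Rr$-linearly equivalent to a klt boundary, and a $(K_V+\Delta+\epsilon H)$-MMP with scaling of $H$ is a $(K_V+\Delta)$-MMP.

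\begin{thm}[{\cite[Theorems 1.1 and 1.5]{HMX14}}]\label{thm: hmx}
Fix a positive integer $d$ and a DCC set $\Lambda\subset[0,1]$, and consider all lc pairs $(W,\Delta)$ with $\dim W\leq d$ and $\Coef(\Delta)\subset\Lambda$.
\begin{enumerate}
\item The thresholds $\lct(W,\Delta;S)$, where $S$ is a non-zero reduced $\Qq$-Cartier divisor, form an ACC set.
\item The coefficients of those $\Delta$ for which $W$ is projective and $K_W+\Delta\equiv 0$ form a finite set.
\end{enumerate}
\end{thm}

\section{Algebraically integrable subfoliations}\label{sec: subfoliations}

In this section we construct the subfoliation $\Hh$ and relate both $K_{\Ff}$ and $K_{\Hh}$ to the canonical divisor of a leaf of $\Hh$.

\subsection{The positive part of a foliation}

The construction below is standard. The inequality of degrees is what matters for us.

\begin{lem}\label{lem: positive part}
Let $X$ be a normal projective variety with a fixed ample Cartier divisor $A$, and let $\Ff$ be a foliation on $X$ with $\deg K_{\Ff}<0$. Then there is an algebraically integrable foliation $0\neq\Hh\subset\Ff$ such that $\deg K_{\Hh}\leq\deg K_{\Ff}$.
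\end{lem}

\begin{proof}
Take a resolution $h\colon Y\to X$ and consider the movable class $\alpha:=(h^*A)^{\dim X-1}$. Let
$$0=\Ee_0\subset\Ee_1\subset\dots\subset\Ee_l=\Ff_Y$$
be the Harder-Narasimhan filtration, with slopes $s_1>\dots>s_l$. By \eqref{eq: degree}, $c_1(\Ff_Y)\cdot\alpha>0$, so $s_1>0$. Let $k$ be the largest index with $s_k>0$, and put $\Ee:=\Ee_k$. Then $\Ee$ is saturated in $\Ff_Y$, hence in $T_Y$, and
$$\mu_{\min}(\Ee)=s_k>0,\qquad c_1(\Ee)\cdot\alpha\geq c_1(\Ff_Y)\cdot\alpha.$$

We check that $\Ee$ is closed under the Lie bracket. This is clear if $k=l$. If $k<l$, the bracket of $\Ff_Y$ induces an $\Oo_Y$-linear map
$$(\Ee\otimes\Ee)^{\vee\vee}\to(\Ff_Y/\Ee)^{\vee\vee},$$
which vanishes because $2s_k>0\geq s_{k+1}$. As $\Ff_Y/\Ee$ is torsion-free, we get $[\Ee,\Ee]\subset\Ee$.

Thus $\Ee$ is a foliation, and it is algebraically integrable by Theorem \ref{thm: algebraicity}. Let $\Hh$ be the foliation on $X$ with $\Hh_Y=\Ee$. Then $\deg K_{\Hh}\leq\deg K_{\Ff}$ by \eqref{eq: degree}.
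\end{proof}

\subsection{Restriction to a general fiber}

Throughout this subsection, $f\colon Y\to Z$ is a contraction between smooth projective varieties with $\dim Y>\dim Z$, and $\Hh$ is the foliation induced by $f$. The first lemma is a form of the well-known fact that a foliation containing $\Hh$ descends to $Z$ (cf. \cite[Lemma 6.7]{AD13}).

\begin{lem}\label{lem: restriction}
If $\Ff$ is a foliation on $Y$ containing $\Hh$, then $K_{\Ff}|_V\sim K_V$ for a general fiber $V$ of $f$.
\end{lem}

\begin{proof}
The sheaf $\Ff$ is a subbundle of $T_Y$ outside a closed set $\Sigma$ of codimension at least $2$. Let $V=f^{-1}(z)$ be a general fiber. Then $f$ is smooth along $V$, the set $V\cap\Sigma$ has codimension at least $2$ in $V$, and $V^\circ:=V\setminus\Sigma$ is connected.

By the Frobenius theorem, near any point of $V^\circ$ we have $\Ff=\ker dg$ for a holomorphic submersion $g$. Since $\ker df\subset\Ff$, we may locally write $g=\bar g\circ f$. Hence the subspace $df(\Ff|_y)=\ker(d\bar g)_z$ of the tangent space of $Z$ at $z$ is locally constant as a function of $y\in V^\circ$. It is therefore a fixed subspace $L$, and $df$ gives an exact sequence of algebraic vector bundles
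$$0\to T_{V^\circ}\to\Ff|_{V^\circ}\to L\otimes_{\Cc}\Oo_{V^\circ}\to 0.$$
Taking determinants proves the claim on $V^\circ$, hence on $V$.
\end{proof}

\begin{lem}\label{lem: non pseff}
Let $(Y,\Delta)$ be a log smooth pair. If $K_{\Hh}+\Delta$ is not pseudo-effective, then $K_V+\Delta|_V$ is not pseudo-effective for a very general fiber $V$ of $f$.
\end{lem}

\begin{proof}
Let $H$ be a general very ample divisor on $Y$. The pseudo-effective cone is closed. So we can find $\epsilon>0$ and a $\Qq$-divisor $\Theta\geq\Delta+\epsilon H$, supported on $\Supp\Delta\cup H$, such that $(Y,\Theta)$ is a log smooth pair and $K_{\Hh}+\Theta$ is not pseudo-effective.

By Theorem \ref{thm: weak positivity} and semicontinuity, for each $m>0$ with $m\Theta$ integral, the group $H^0(V,m(K_V+\Theta|_V))$ vanishes for a general fiber $V$. For a very general fiber it vanishes for all such $m$, so $K_V+\Theta|_V$ is not big. Since $(\Theta-\Delta)|_V$ is big, $K_V+\Delta|_V$ is not pseudo-effective.
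\end{proof}

\section{Pseudo-effective thresholds}\label{sec: thresholds}

This section concerns usual pairs only. The argument is that of \cite[Proposition 8.7]{DHP13} and \cite[Lemma 3.1]{Gon15}, and we give it in full.

\begin{lem}\label{lem: threshold}
Let $(V,C+S)$ be a projective log smooth pair, where $C\geq 0$ and $S$ is a reduced divisor having no common component with $C$. Let $b\in(0,1]$. Assume that $K_V+C+bS$ is pseudo-effective, and that $K_V+C+tS$ is not pseudo-effective for any rational $t\in[0,b)$. Then there is a projective lc pair $(W,B_W)$ such that $1\leq\dim W\leq\dim V$, $K_W+B_W\equiv 0$, and
$$b\in\Coef(B_W)\subset\Coef(C)\cup\{b\}.$$
\end{lem}

\begin{proof}
Choose rational numbers $t_i\in(0,b)$ converging to $b$. Theorem \ref{thm: mfs}, applied to $(V,C+t_iS)$, gives a birational map $V\dashrightarrow V_i$ and a Mori fiber space $V_i\to T_i$. Let $C_i$ and $S_i$ be the pushforwards of $C$ and $S$. The divisor $K_{V_i}+C_i+bS_i$ is pseudo-effective, being the pushforward of $K_V+C+bS$. Since $\rho(V_i/T_i)=1$ and $\dim T_i<\dim V_i$, it is nef over $T_i$. On the other hand, $K_{V_i}+C_i+t_iS_i$ is anti-ample over $T_i$. It follows that $S_i$ is ample over $T_i$, and that
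$$K_{V_i}+C_i+u_iS_i\equiv_{T_i}0\quad\text{for some }u_i\in(t_i,b].$$

We have $\lct(V_i,C_i;S_i)\geq t_i$, and these thresholds form an ACC set by Theorem \ref{thm: hmx}(1). As $t_i\to b$, they are at least $b$ for $i\gg 0$. After discarding finitely many indices, we may therefore assume that every $(V_i,C_i+u_iS_i)$ is lc.

Let $W_i$ be a general fiber of $V_i\to T_i$, and put $B_{W_i}:=(C_i+u_iS_i)|_{W_i}$. Then $(W_i,B_{W_i})$ is a projective lc pair with $1\leq\dim W_i\leq\dim V$ and $K_{W_i}+B_{W_i}\equiv 0$. The components of $C_i+S_i$ restrict to reduced divisors on $W_i$ without common components, and $S_i|_{W_i}\neq 0$ because it is ample. Hence
$$u_i\in\Coef(B_{W_i})\subset\Coef(C)\cup\{u_i\}.$$
Since $u_i\leq b$ and $u_i\to b$, the set $\Coef(C)\cup\{u_i\}_i$ is a DCC set. By Theorem \ref{thm: hmx}(2), the $u_i$ take only finitely many values. Thus $u_i=b$ for $i\gg 0$, and $(W_i,B_{W_i})$ is the required pair.
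\end{proof}

\section{Proofs of Theorems \ref{thm: global acc} and \ref{thm: reduction} and Corollary \ref{cor: same sets}}\label{sec: proofs}

\begin{proof}[Proof of Theorem \ref{thm: reduction}]
Write $B=B'+bS$, where $S$ is a prime divisor which is not a component of $B'$. Fix an ample Cartier divisor $A$ on $X$.

\medskip

\noindent\textbf{Step 1}. We construct a log smooth pair on a leaf.

Since $\deg K_{\Ff}=-\deg B<0$, Lemma \ref{lem: positive part} gives an algebraically integrable foliation $0\neq\Hh\subset\Ff$ with $\deg K_{\Hh}\leq\deg K_{\Ff}$. Let $X\dashrightarrow Z$ be a dominant rational map inducing $\Hh$. We replace $Z$ by a smooth projective model of the algebraic closure of $\Cc(Z)$ in $\Cc(X)$, which does not change $\Hh$. Let $h\colon Y\to X$ be a log resolution of $(X,\Supp B)$, in the usual sense, such that the induced map $f\colon Y\to Z$ is a morphism. Then $f$ is a contraction which induces $\Hh_Y$, and $\Hh_Y\subset\Ff_Y$.

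Let $S_Y:=h^{-1}_*S$, and let $C$ be the sum of $h^{-1}_*B'$ and the reduced exceptional divisor of $h$. The coefficients of $B$ are at most $1$, so $(Y,C+S_Y)$ is a log smooth pair. Let $V$ be a very general fiber of $f$, and put $C_V:=C|_V$ and $S_V:=S_Y|_V$. By generic smoothness, $(V,C_V+S_V)$ is a log smooth pair, $S_V$ is reduced and has no common component with $C_V$, and
\begin{equation}\label{eq: leaf}
1\leq\dim V=\rk\Hh\leq\rk\Ff,\qquad\Coef(C_V)\subset\Coef(B)\cup\{1\}.
\end{equation}

\medskip

\noindent\textbf{Step 2}. We show that $K_V+C_V+bS_V$ is pseudo-effective.

Since $(X,\Ff,B)$ is lc, there is an $h$-exceptional $\Rr$-divisor $E\geq 0$ such that
$$K_{\Ff_Y}+C+bS_Y=h^*(K_{\Ff}+B)+E\equiv E.$$
The fiber $V$ is not contained in $\Supp E$, so Lemma \ref{lem: restriction} gives
$$K_V+C_V+bS_V\equiv E|_V\geq 0.$$

\medskip

\noindent\textbf{Step 3}. We show that $K_V+C_V+tS_V$ is not pseudo-effective for any rational $t\in[0,b)$.

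For such $t$ we have
\begin{align*}
\deg h_*(K_{\Hh_Y}+C+tS_Y)&=\deg(K_{\Hh}+B'+tS)\\
&\leq\deg(K_{\Ff}+B'+tS)=-(b-t)\deg S<0.
\end{align*}
By \eqref{eq: degree}, $K_{\Hh_Y}+C+tS_Y$ is not pseudo-effective. By Lemma \ref{lem: non pseff}, neither is $K_V+C_V+tS_V$. There are only countably many $t$, so one very general fiber works for all of them.

\medskip

By Steps 2 and 3, Lemma \ref{lem: threshold} applies to $(V,C_V+S_V)$ and $b$. By \eqref{eq: leaf}, the resulting pair $(W,B_W)$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: global acc}]
Let $\Lambda_0$ be the finite set given by Theorem \ref{thm: hmx}(2) for $d=r$ and $\Lambda=\Gamma\cup\{1\}$. Theorem \ref{thm: reduction} shows that $\Coef(B)\subset\Lambda_0$. We take $\Gamma_0:=\Gamma\cap(\Lambda_0\cup\{0\})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: same sets}]
A foliated triple $(W,T_W,B_W)$ is lc exactly when the pair $(W,B_W)$ is lc, and $K_{T_W}=K_W$. The corollary is thus a consequence of Theorem \ref{thm: reduction}.
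\end{proof}

\end{document}
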